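# Polynomial permutation stability and virtual nilpotence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that finitely generated virtually nilpotent groups are polynomially stable in permutations, and that every other finitely generated virtually solvable group has at least exponential stability growth. This gives finitely presented stable groups that are not polynomially stable, and answers two questions of Bradford. More generally, polynomial stability characterises virtual nilpotence among finitely generated residually finite groups whose finite quotients do not involve every finite group. We also show that the stability rate of $\mathbb Z^d$ is $\Theta(\delta^{1/d})$ for $d\ge2$, solving a problem of Becker and Mosheiff.

## 1. Introduction

Let $\Gamma$ be generated by a finite set $S$, and let $\pi:\mathbb F_S\to\Gamma$ be the quotient map from the free group. For a finite set $X$, let $d_X$ be the normalised Hamming metric on $\mathrm{Sym}(X)$.

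Let $0<\delta\le1$ and let $E\subseteq\ker\pi$ be finite. The pair $(\delta,E)$ is *valid for $\varepsilon$* if the following holds. Whenever a homomorphism $\rho:\mathbb F_S\to\mathrm{Sym}(X)$ satisfies $d_X(\rho(w),1)<\delta$ for all $w\in E$, there is an action $\phi$ of $\Gamma$ on $X$ with $d_X(\rho(s),\phi(s))<\varepsilon$ for all $s\in S$. Bradford's *stability growth function* [Bra] is
$$F_\Gamma(x)=\inf\Big\{\delta^{-1}\sum_{w\in E}|w| \;:\; (\delta,E)\text{ is valid for }1/x\Big\}\in[0,\infty].$$
It is nondecreasing. The group is *stable* if $F_\Gamma$ is finite, and *polynomially stable* if $F_\Gamma$ is bounded by a polynomial.

For a finite presentation $\langle S\mid E\rangle$, the *defect* of $\rho$ is $\sum_{w\in E}d_X(\rho(w),1)$. The *stability rate* $\mathrm{SR}_\Gamma(\delta)$ of Becker and Mosheiff [BM] is the supremum of $\min_\phi\sum_{s\in S}d_X(\rho(s),\phi(s))$ over all $\rho$ of defect at most $\delta$. If $\mathrm{SR}_\Gamma(\delta)<1/x$, then $F_\Gamma(x)=O(1/\delta)$. We prove upper bounds for $\mathrm{SR}_\Gamma$ and lower bounds for $F_\Gamma$, so our results hold for both notions.

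### Previous results

Stability is known for finite groups [GR], finitely generated abelian groups [AP], virtually polycyclic groups and the Baumslag–Solitar groups $\mathrm{BS}(1,n)$ [BLT], lamplighter groups [LL], and the Grigorchuk group [Zh]. The main quantitative results are these.

* Becker and Mosheiff [BM] proved that finitely generated abelian groups are polynomially stable. For $d\ge2$ they obtained $\delta^{1/d}\ll\mathrm{SR}_{\mathbb Z^d}(\delta)\ll\delta^{1/D(d)}$, with $D(d)$ exponential in $d$, and posed the problem of closing this gap.
* Bradford [Bra] constructed infinitely presented stable groups with arbitrarily large $F_\Gamma$, and deduced $x^{d/2}\ll F_{\mathbb Z^d}(x)\ll x^{D(d)}$ from [BM]. He asked whether a finitely presented group can be stable but not polynomially stable (Question 5.1; see also [BLM, Problem II.16]). He also asked whether all finitely generated nilpotent groups, or all polycyclic groups, are polynomially stable (Question 5.2).

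### New results

**Theorem A.** *If $\Gamma$ is finitely generated and virtually nilpotent, there are $C,D$ with $\mathrm{SR}_\Gamma(\delta)\le C\delta^{1/D}$. In particular, $\Gamma$ is polynomially stable.*

**Theorem B.** *If $\Gamma$ is finitely generated and virtually solvable, but not virtually nilpotent, there is $c>0$ with $F_\Gamma(x)\ge e^{cx}$ for all large $x$.*

Thus stability growth obeys the same dichotomy as word growth in the Milnor–Wolf theorem. By [BLT], the group $\mathrm{BS}(1,2)$ and all polycyclic groups of exponential growth are therefore **finitely presented, stable, and not polynomially stable**. This settles Question 5.1 and both parts of Question 5.2 of [Bra]. Theorem B also applies to the lamplighter group, which by contrast is polynomially stable in the Hilbert–Schmidt sense [HS].

Call $\Gamma$ *restricted* if some finite group is not a section of any finite quotient of $\Gamma$. All groups satisfying a law are restricted, and so are all $p$-groups.

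**Theorem C.** *A finitely generated, residually finite, restricted group is polynomially stable if and only if it is virtually nilpotent.*

For example, the Grigorchuk group is stable but not polynomially stable. Since stable sofic groups are residually finite [GR], one may replace "residually finite" by "sofic". Free groups show that "restricted" cannot be dropped. Theorem C is the only one of our theorems that uses the classification of finite simple groups.

**Theorem D.** *For every $d\ge2$ we have $\mathrm{SR}_{\mathbb Z^d}(\delta)\asymp_d\delta^{1/d}$ as $\delta\to0$, and $F_{\mathbb Z^d}(x)\asymp_d x^d$ as $x\to\infty$.*

In particular, two permutations that commute up to $\delta$ are within $O(\sqrt\delta)$ of a commuting pair, and this is optimal.

Sections 2 and 3 prove Theorem A. A recurrence argument shows that most local stabilisers have normalisers of polynomial index, and this gives exact tilings by nearly invariant sets. Section 4 proves a rigidity lemma for permutation groups, from which Theorems B and C follow in Sections 5 and 6. Section 7 proves Theorem D.

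## 2. Subgroups of virtually nilpotent groups

In Sections 2 and 3, $\Gamma$ is virtually nilpotent, $B_r$ is its word ball of radius $r\ge2$, and implied constants depend only on $\Gamma$ and its presentation. We use that $|B_r|=r^{O(1)}$ and that $\Gamma$ has polynomial Dehn function [GHR]. Ascending chains of subgroups of a finitely generated virtually nilpotent group terminate, so $gHg^{-1}\le H$ implies $gHg^{-1}=H$.

Fix a torsion-free nilpotent normal subgroup $N$ of finite index, and embed $N$ in a unitriangular group $U=\mathrm{UT}_m(\mathbb Z)$. Write $N^q$ for the subgroup generated by the $q$-th powers in $N$. There is a central series $U=U_1>\dots>U_{e+1}=1$ in which $U_{i+1}$ is the kernel of a homomorphism $\chi_i:U_i\to\mathbb Z$ given by a matrix entry.

Let $\|u\|$ be the largest absolute value of an entry of $u$. A product of $k$ elements of norm at most $r$ has norm $(kr)^{O(1)}$. For rational $t$,
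$$u^t=\sum_{j<m}\binom tj(u-1)^j.\tag{1}$$

The next two lemmas collect polynomial bounds. Closely related bounds for membership and separability appear in [MMNV] and [DP].

**Lemma 2.1.** *Let $L\le U$ be generated by a set $A$ of elements of norm at most $r$. Put $L_i=L\cap U_i$ and $\chi_i(L_i)=c_i\mathbb Z$, with $c_i\ge0$. There are $b_i\in L_i$ of $A$-length $r^{O(1)}$ with $\chi_i(b_i)=c_i$, where $b_i=1$ if $c_i=0$. Every $g\in L$ with $\|g\|\le r$ has $A$-length $r^{O(1)}$.*

*Proof.* Suppose inductively that $L_i$ is generated by a set $A_i$ of elements of $A$-length $r^{O(1)}$. If $c_i=0$, take $A_{i+1}=A_i$. Otherwise, the integers $\chi_i(a)$ for $a\in A_i$ have size $r^{O(1)}$, so their greatest common divisor is a signed sum of $r^{O(1)}$ of them. This gives $b_i$.

Put $a'=ab_i^{-\chi_i(a)/c_i}$. The group $L_{i+1}$ is generated by the elements $b_i^ja'b_i^{-j}$, with $a\in A_i$ and $j\in\mathbb Z$. It suffices to take $0\le j\le m$. Indeed, these conjugates generate the same subgroup as $a',[b_i,a'],[b_i,[b_i,a']],\dots$, a sequence that becomes trivial within $m$ steps. Conjugation by $b_i$ maps this subgroup into itself, hence onto itself. This defines $A_{i+1}$.

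Finally, successive division gives $g=b_1^{k_1}\cdots b_e^{k_e}$ with all $|k_i|\le r^{O(1)}$. ∎

Taking $L=N$ shows that norm and word length are polynomially equivalent on $N$.

**Lemma 2.2.** *Let $H=\langle A\rangle$, where $A\subseteq B_r$.*

1. *Every element of $H\cap B_r$ has $A$-length $r^{O(1)}$.*
2. *There are only $r^{O(1)}$ such subgroups $H$.*
3. *If $H$ has finite index in $H'\le\Gamma$ and $HN=H'N$, then $H'$ is generated by elements of length $r^{O(1)}$.*
4. *For each positive integer $j\le r$ there is $M\trianglelefteq\Gamma$ of index $r^{O(1)}$, with $M\le N^j$ and $HM\cap B_r=H\cap B_r$.*

*Proof.* By Schreier's lemma, $L=H\cap N$ has generators, and coset representatives in $H$, of bounded $A$-length. Apply Lemma 2.1 to $L$. Part 1 follows. The $b_i$ and the coset representatives form a generating set of $H$ of bounded size and polynomial length, which gives part 2.

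For part 3, the group $H'\cap N$ lies in the rational Mal'cev completion of $L$. This consists of the products $b_1^{t_1}\cdots b_e^{t_e}$ with $t_i\in\mathbb Q$. Multiplying by elements of $L$, we can reduce $t_1,t_2,\dots$ in turn to $[0,1)$. By (1), every coset of $L$ in $H'\cap N$ then has a representative of norm $r^{O(1)}$. Since $H'=H(H'\cap N)$, part 3 follows.

For part 4, let $U(q)$ be the kernel of reduction modulo $q$. By (1), $u^{m!q}\in U(q)$ for all $u\in U$. For an integer $T$ chosen below, put
$$q_{e+1}=T,\qquad q_i=m!\max(c_i,1)\,q_{i+1},\qquad M=N^{j\,m!\,q_1}\le U(q_1).$$
Let $g\in HM\cap B_r$. Dividing by a coset representative gives $g_1\in LU(q_1)$ of norm $r^{O(1)}$. We must show that $g_1\in L$.

We construct elements $g_i\in Lg_1$ that lie in $U_i\cap L_iU(q_i)$. Given $g_i$, write $g_i=b_i^{k'}lu$ with $l\in L_{i+1}$ and $u\in U(q_i)$. Then $\chi_i(g_i)\equiv k'c_i\pmod{q_i}$.

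* If $c_i=0$ and $\|g_i\|<T$, then $\chi_i(g_i)=0$. Put $g_{i+1}=g_i$.
* If $c_i>0$, then $\chi_i(g_i)=kc_i$ with $k\equiv k'\pmod{m!q_{i+1}}$. Put $g_{i+1}=b_i^{-k}g_i$. This lies in $U_{i+1}\cap L_{i+1}U(q_{i+1})$.

The norms of the $g_i$ are bounded by $r^{O(1)}$ independently of $T$. Choose $T=r^{O(1)}$ above this bound. Then the construction reaches $g_{e+1}=1$, so $g_1\in L$. Also $[N:N^q]\le q^e$ for every $q$, so $M$ has polynomial index. ∎

The next lemma is an effective version of Weiss's method of lifting tiles from finite quotients [We].

**Lemma 2.3.** *Let $r$ be large. Suppose that $H$ is generated by a subset of $B_r$ and that $[N:N\cap N_\Gamma(H)]\le r$. Then the Schreier graph $\Gamma/H$ can be partitioned into tiles of diameter $r^{O(1)}$ with the following property. Each tile $T$ carries a $\Gamma$-action that agrees with the action on $\Gamma/H$ at all but $O(|T|/r)$ pairs in $S\times T$.*

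*Proof.* Put $j=[N:N\cap N_\Gamma(H)]$. Subgroups of $N$ are subnormal, so $N^j\le N_\Gamma(H)$. Apply Lemma 2.2(4) with $r^3$ in place of $r$, and put $K=HM$. Then $N_\Gamma(H)$ contains $K$ and normalises it.

Every element of $\Gamma$ has the form $gn$ with $|g|\le[\Gamma:N]r$ and $n\in N_\Gamma(H)$. If $u\in B_{2r^2+1}$ fixes $gnK$, then $g^{-1}ug\in K\cap B_{r^3}\subseteq H$, so $u$ fixes $gnH$. Hence every ball of radius $r^2$ in $\Gamma/K$ lifts to $\Gamma/H$, together with all its internal edges.

Partition $\Gamma/K$ by the standard ball-growing procedure. While the remaining set $W$ is nonempty, choose $x\in W$ and $k<r^2$ with
$$|W\cap B(x,k+1)|\le(1+1/r)\,|W\cap B(x,k)|,$$
and remove $W\cap B(x,k)$ as a piece. Such a $k$ exists because $(1+1/r)^{r^2}>|B_{r^2}|$. Only $O(|\Gamma/K|/r)$ edges join different pieces.

Lift each piece to within distance $[\Gamma:K]+r^2$ of the base point of $\Gamma/H$. The union $T$ of the lifts has diameter $r^{O(1)}$ and maps bijectively to $\Gamma/K$. The action transported from $\Gamma/K$ has the required property. Finally, $K/H$ acts freely on $\Gamma/H$ by labelled graph automorphisms, with quotient $\Gamma/K$. So the translates of $T$ partition $\Gamma/H$. ∎

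## 3. Proof of Theorem A

Let $r_0$ be a large integer. Put $J=e+[\Gamma:N]$ and $r_{i+1}=r_i^a$, where $a$ is a sufficiently large constant. All exponents written as $O(1)$ below are independent of $a$. We show that, for a suitable constant $D$, every $\rho:\mathbb F_S\to\mathrm{Sym}(X)$ of defect at most $r_0^{-D}$ is within $O(1/r_0)$ of an action. This proves the theorem.

**Step 1: local stabilisers.** Call $x\in X$ *good* if any two words of length at most $r_{J+1}$ that are equal in $\Gamma$ agree at $x$. Choose a geodesic word $w_g$ for each $g\in\Gamma$. A point is good if it is fixed by all the words $w_{sg}^{-1}sw_g$ with $g\in B_{r_{J+1}}$ and $s\in S^{\pm1}$. There are polynomially many such words, and each has polynomial area. So for large $D$, all but $|X|/r_0$ points are good.

For good $x$ and $r\le r_J$, put
$$H_x(r)=\langle g\in B_r: gx=x\rangle.$$
By Lemma 2.2(1), if $a$ is large then
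$$H_x(r)\cap B_r=\{g\in B_r:gx=x\}.\tag{2}$$
Hence the labelled ball of radius $r/3$ about $x$ is isomorphic to the corresponding ball about the base point of $\Gamma/H_x(r)$.

**Step 2: a gap between scales.** The sum of the Hirsch length of $H_x(r_i)$ and $|H_x(r_i)N/N|$ is nondecreasing in $i$ and lies in $\{1,\dots,J\}$. So it takes the same value at $i$ and $i+1$, for some $i<J$. Fix such an $i$ and call it the *level* of $x$. Lemma 2.2(3) and (2) give
$$H_x(r_{i+1})=H_x(r_i^c),\tag{3}$$
where the constant $c$ is independent of $a$, and we take $a\ge c$.

**Step 3: recurrence.** Let $z_1,\dots,z_h\in N$ represent generators of the nontrivial cyclic factors of the series $(N\cap U_i)$. Fix words for them, and let $\sigma_1,\dots,\sigma_h$ be the corresponding permutations of $X$.

Fix $i<J$ and colour each good point $y$ by $H_y(r_i^c)$. By Lemma 2.2(2), the number of colours is at most some $\kappa=r_i^{O(1)}$. Fix $l$, and call a good point $y$ *exceptional* if none of the points $\sigma_l^ky$, $1\le k\le\kappa r_0$, is good and of the same colour as $y$.

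For exceptional points of one colour, the segments $\{\sigma_l^ky:0\le k<\kappa r_0\}$ are disjoint and have $\kappa r_0$ elements each. So there are at most $|X|/r_0$ exceptional points. Call a good point *regular* if it is not exceptional for any pair $(i,l)$. All but $O(|X|/r_0)$ points are regular.

Let $x$ be regular of level $i$, and let $H$ be the group in (3). For each $l$ there is $1\le k\le r_i^{O(1)}$ such that $\sigma_l^kx$ has colour $H$. For $g\in H\cap B_{r_i^c}$, the word $z_l^{-k}w_gz_l^k$ then fixes $x$ and has length $r_i^{O(1)}\le r_{i+1}$. Thus $z_l^{-k}Hz_l^k\le H$, so $z_l^k$ normalises $H$. It follows that
$$[N:N\cap N_\Gamma(H)]\le r_i^{O(1)}.$$
By Lemma 2.3, $\Gamma/H$ has a tiling with relative error $O(1/r_0)$ whose tiles have diameter at most $\Delta_i=r_i^{c'}$. The constant $c'$ is independent of $a$, so we may assume that $10r_i^2\Delta_i\le r_{i+1}$.

**Step 4: packing the tiles.** Start with $W$ equal to the set of regular points. While $W\ne\emptyset$, choose $x\in W$ of maximal level $i$. By polynomial growth, there is $k<2r_i^2$ with
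$$|W\cap B(x,(k+2)\Delta_i)|\le(1+1/r_0)\,|W\cap B(x,k\Delta_i)|.$$
Using the local isomorphism with $\Gamma/H_x(r_{i+1})$, select all the tiles that meet $W\cap B(x,k\Delta_i)$. Then delete $B(x,(k+2)\Delta_i)$ from $W$.

The selected tiles are at distance greater than $\Delta_i$ from the new set $W$. Later tiles meet this set and have diameter at most $\Delta_i$, so all selected tiles are disjoint. At each stage they cover all but a proportion $1/r_0$ of the points deleted from $W$. Hence they cover all but $O(|X|/r_0)$ points of $X$.

Let $\Gamma$ act on each tile as in Lemma 2.3, and trivially on the remaining points. This action is within $O(1/r_0)$ of $\rho$. ∎

## 4. A rigidity lemma

Let $0<\mu\le1$. Say that a group is *$\mu$-spread* if, in every primitive action of a subgroup of one of its finite quotients, each element acts trivially or moves at least a proportion $\mu$ of the points.

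A group with a solvable normal subgroup of index $m$ is $\min(1/2,1/m)$-spread. Indeed, each primitive group in question has order at most $m$ or has a nontrivial solvable normal subgroup. In the latter case it is affine, and a nonidentity affine map fixes at most half of the points.

**Lemma 4.1.** *Let $\Omega$ and $Y$ be finite sets, let $G\le\mathrm{Sym}(\Omega)$ be $\mu$-spread, and put $\eta=\mu/4000$. Let $\iota,\iota'$ be independent, identically distributed, partially defined injections $Y\to\Omega$. Let $g$ be a random element of $G$, which may depend on both. Say that $y$ agrees if $\iota(y)$ and $\iota'(y)$ are defined and $g\iota(y)=\iota'(y)$. If every $y\in Y$ agrees with probability at least $1-\eta$, then $|Y|\le|\Omega|$.*

*Proof.* We use two observations. First, if two independent copies of a random variable are defined and equal with probability at least $p$, then some value has probability at least $p$. Second, for any $G$-valued function $u$ we may *normalise* by replacing
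$$(\iota,\iota',g)\quad\text{with}\quad\big(u(\iota)\iota,\;u(\iota')\iota',\;u(\iota')\,g\,u(\iota)^{-1}\big).$$
This preserves the hypotheses and the agreement events.

Suppose that $|Y|>|\Omega|$. For each $y$, some $G$-orbit contains $\iota(y)$ with probability at least $1-\eta$. Some orbit $O$ is assigned more than $|O|$ points in this way. Take a maximal chain $\mathcal P_0=\{O\},\mathcal P_1,\dots$ of successively finer $G$-invariant partitions of $O$. We prove the following by induction on $i$.

> $(*_i)$ After normalising, there are $B\in\mathcal P_i$ and $Y_i\subseteq Y$ with $|Y_i|>|B|$, such that $\Pr[\iota(y)\in B]\ge1-10\eta$ for every $y\in Y_i$.

We have just proved $(*_0)$. For the partition into singletons, $(*_i)$ contradicts injectivity. So it remains to deduce $(*_{i+1})$ from $(*_i)$.

Let $\Delta$ be the set of blocks of $\mathcal P_{i+1}$ inside $B$. The stabiliser $G_B$ acts primitively on $\Delta$. Put $\beta=84\eta/\mu$, so that $20\beta<1/2$.

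*Descending one level.* Call two partial injections *close* if, for at least $(1-\mu/4)|Y_i|$ points $y\in Y_i$, they send $y$ into the same member of $\Delta$. For $y\in Y_i$, the event that $y$ agrees and $\iota(y),\iota'(y)\in B$ has probability at least $1-21\eta$. By Markov's inequality, with probability at least $1-\beta$ we have $g\in G_B$ and $g\iota$ is close to $\iota'$.

By independence, there is a fixed $\iota_0$ such that, with probability at least $1-\beta$, some $G_B$-translate of $\iota$ is close to $\iota_0$. Normalise by elements of $G_B$ so that $\iota$ itself is close to $\iota_0$ with this probability. The preceding estimates still hold.

With probability at least $1-3\beta$, we now have $g\in G_B$, and consecutive members of the sequence $g\iota,\iota',\iota_0,\iota$ are close. In that event, for at least $(1-3\mu/4)|Y_i|>(1-\mu)|B|$ points $y$, the point $\iota(y)$ lies in a member of $\Delta$ fixed by $g$. Since $\iota$ is injective, $g$ fixes more than $(1-\mu)|\Delta|$ members of $\Delta$. So $g$ acts trivially on $\Delta$.

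Hence, for each $y\in Y_i$, the points $\iota(y)$ and $\iota'(y)$ lie in the same member of $\Delta$ with probability at least $1-3\beta-21\eta\ge1-4\beta$. By the first observation and the pigeonhole principle, there are $B'\in\Delta$ and $Y_{i+1}\subseteq Y_i$ with $|Y_{i+1}|>|B'|$ and
$$\Pr[\iota(y)\in B']\ge1-4\beta\qquad(y\in Y_{i+1}).$$

*Restoring the error bound.* Let $B(\iota)\in\mathcal P_{i+1}$ be the block that contains $\iota(z)$ for more than half of all $z\in Y_{i+1}$. If there is no such block, put $B(\iota)=B'$. Fix $y\in Y_{i+1}$ and consider two events:

* $\mathcal A$: the map $\iota'$ sends $y$, and more than three quarters of $Y_{i+1}$, into $B'$;
* $\mathcal E$: the point $y$, and at least three quarters of $Y_{i+1}$, agree.

By Markov's inequality, $\Pr[\mathcal A]\ge1-20\beta>1/2$ and $\Pr[\mathcal E]\ge1-5\eta$. On $\mathcal A\cap\mathcal E$ we have $\iota(y)\in g^{-1}B'=B(\iota)$. Since $\mathcal A$ is independent of $\iota$,
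$$\tfrac12\Pr[\iota(y)\in B(\iota)\text{ fails}]\le\Pr[\mathcal E\text{ fails}]\le5\eta.$$
Normalising so that $B(\iota)$ is moved to $B'$ gives $(*_{i+1})$. ∎

We apply the lemma to an action with one point deleted. This construction of almost-actions was used in [BL] and [BM].

**Proposition 4.2.** *Let $\Gamma$ be $\mu$-spread, and put $C_0=24000/\mu$. Let $\Gamma$ act on a set $Y$ of size $n$, and let $Q$ be a subgroup of its image in $\mathrm{Sym}(Y)$. Suppose that all $Q$-orbits have size at least $n/m$, and that each element of $Q$ is represented by an $S$-word of length at most $D$, where $m,D\ge1$. If $n\ge C_0mD$, then*
$$F_\Gamma(C_0mD)\ge n-1.$$

*Proof.* Fix $y_0\in Y$ and put $\Omega=Y\setminus\{y_0\}$. Define $\rho(s)\in\mathrm{Sym}(\Omega)$ by deleting $y_0$ from its $s$-cycle. For $w\in\ker\pi$, at most $|w|$ of the closed paths in $Y$ labelled $w$ visit $y_0$. Hence
$$d_\Omega(\rho(w),1)\le|w|/(n-1).\tag{4}$$

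Put $\varepsilon=1/(C_0mD)$. Suppose that an action $\phi$ of $\Gamma$ on $\Omega$ is $\varepsilon$-close to $\rho$ on every generator. For $q\in Q$, choose a representing word $w_q$ of length at most $D$. Then $\phi(w_q)y$ is defined and equals $qy$ for all but $D(\varepsilon n+3)$ points $y\in Y$.

Choose $q,q'\in Q$ independently and uniformly. Put $\iota(y)=qy$ and $\iota'(y)=q'y$ whenever these points lie in $\Omega$, and put $g=\phi(w_{q'q^{-1}})$. The point $qy$ is uniform in the $Q$-orbit of $y$ and independent of $q'q^{-1}$. So each $y$ fails to agree with probability at most
$$mD(\varepsilon+3/n)\le4/C_0<\eta.$$
Lemma 4.1, with $G=\phi(\Gamma)$, gives $n\le n-1$. Thus no such $\phi$ exists.

Any pair $(\delta,E)$ valid for $\varepsilon$ must therefore have some $w\in E$ with $d_\Omega(\rho(w),1)\ge\delta$. By (4), $|w|/\delta\ge n-1$. ∎

## 5. Proof of Theorem B

We construct actions to which Proposition 4.2 applies with $m=O(1)$, $D=O(k)$ and $n\ge e^{ck}$, for a set of integers $k$ with bounded gaps. Since $F_\Gamma$ is nondecreasing, this suffices.

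**Step 1: an affine representation.** We use a theorem of Groves, in the form given in [Bre, Theorem 1.6 and §5]. A finitely generated solvable group that is not virtually nilpotent has a finite-index subgroup with a homomorphism to $\mathrm{Aff}(K)=K\rtimes K^\times$, for some field $K$, whose image is not virtually nilpotent. Let $\alpha:\Gamma_0\to\mathrm{Aff}(K)$ be such a homomorphism, with $\Gamma_0$ of finite index in $\Gamma$. Its image contains a map whose multiplier $\lambda_0$ has infinite order, and a translation by some $b\ne0$.

We may take $K$ to be a global field. To see this, let $\mathcal R$ be the finitely generated ring generated by $b^{-1}$ and the coefficients of the image. By [AM, Proposition 5.23], there is a nonzero $u$ in the subring $\mathbb Z[\lambda_0]$ such that every homomorphism from this subring to an algebraically closed field that does not kill $u$ extends to $\mathcal R$. If $\lambda_0$ is transcendental in characteristic zero, send it to a large integer in $\overline{\mathbb Q}$. Otherwise, embed the subring in $\overline{\mathbb Q}$ or $\overline{\mathbb F_p(X)}$. In each case the image of $\mathcal R$ lies in a global field, $\lambda_0$ keeps infinite order, and $b$ stays nonzero.

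Replace $\Gamma_0$ by its normal core. The image is still nonabelian, since its translation subgroup was infinite, and the multiplier homomorphism $\chi:\Gamma_0\to K^\times$ still has infinite image.

Let $g_1=1,\dots,g_\nu$ be coset representatives for $\Gamma_0$. Put $\alpha_i(\gamma)=\alpha(g_i^{-1}\gamma g_i)$, and let $\chi_i$ be its multiplier. For the purpose of constructing actions, we may factor out $\bigcap_i\ker\alpha_i$. Then $M=[\Gamma_0,\Gamma_0]$ is an abelian normal subgroup of $\Gamma$, which we write additively. The $\alpha_i$ embed it in $M_1^\nu$, where $M_1=\alpha(M)\subseteq K$ is a nonzero finitely generated $\mathbb Z[\chi(\Gamma_0)]$-module.

**Step 2: a generic element.** A group is not a finite union of subgroups of infinite index. So we can choose $t\in\Gamma_0$ such that, for each $i$:

* $\chi_i(t)$ has infinite order;
* $|\chi_i(t)|_v\ne1$ at each of the finitely many non-archimedean places $v$ where $|\chi_i|_v$ is nontrivial.

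Every valuation ring of $K$ containing $\chi_i(t)^{\pm1}$ then contains $\chi_i(\Gamma_0)=\chi(\Gamma_0)$. So $\mathbb Z[\chi(\Gamma_0)]$ is integral, hence finite, over $\mathbb Z[\chi_i(t)^{\pm1}]$. It follows that $M$ is a finitely generated $\mathbb Z[t^{\pm1}]$-module. Also, with $\lambda=\chi(t)$, the module $M_1$ is finitely generated over $A=\mathbb Z[\lambda^{\pm1}]\subseteq K$.

The module $M$ is killed by $P(t)$ for some $P\in\mathbb Z[X]$ that vanishes at no complex root of unity. In characteristic $p$, take $P=p$. In characteristic zero, take the product of the integer minimal polynomials of the $\chi_i(t)$.

**Step 3: short representatives.** Fix generators $v_l$ of $M$ over $\mathbb Z[t^{\pm1}]$. An element of $M/(t^k-1)M$ has the form $\sum_lc_l(t)v_l$, with $c_l\in\mathbb Z[X]/(X^k-1)$. Since $P$ is invertible in $\mathbb R[X]/(X^k-1)$, we can write $c_l=Pu_l$ there. Replace $c_l$ by $c_l-P\lfloor u_l\rfloor$, rounding coefficientwise. Its coefficients are now bounded independently of $k$. By Horner's rule, every coset of $(t^k-1)M$ in $M$ has a representative of word length $O(k)$.

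By conjugation, the same holds for each $t_j=g_jtg_j^{-1}$. Put $f_k=\prod_{j=1}^\nu(t_j^k-1)$. Modulo $f_kM$, every element of $M$ is a sum
$$m_1+(t_1^k-1)m_2+(t_1^k-1)(t_2^k-1)m_3+\cdots$$
of $\nu$ terms, in which each $m_j$ has length $O(k)$. Hence every coset of $f_kM$ also has a representative of length $O(k)$.

**Step 4: the actions.** The scalar $\theta_k=\prod_j(\chi_i(t_j)^k-1)$ is nonzero. It does not depend on $i$, because changing $i$ permutes its factors. One of the factors is $\lambda^k-1$.

Choose the origin so that $\alpha(t)$ fixes $0$. If $\alpha(\gamma)$ has translation part $b$, then $\alpha([t,\gamma])$ is translation by $(\lambda-1)b$. So $\Gamma_0$ acts affinely on $M'=(\lambda-1)^{-1}M_1$, and hence on $Y_0=M'/\theta_kM'$. Proper quotients of the domain $A$ are finite, so finitely generated torsion $A$-modules are finite. In particular, $Y_0$ and $M'/M_1$ are finite.

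Let $Y=\Gamma\times_{\Gamma_0}Y_0$ be the induced $\Gamma$-set, and let $Q$ be the image of $M$ in $\mathrm{Sym}(Y)$. The subgroup $f_kM$ acts trivially, so all elements of $Q$ have length $O(k)$. On each of the $\nu$ copies of $Y_0$, the group $Q$ acts by the translations in $M_1$. Its orbits therefore have size at least $|Y|/(\nu[M':M_1])$.

**Step 5: their size.** The module $M'$ has a nonzero free $A$-submodule $M''$ of finite index. Multiplication by $\lambda^k-1$ is injective, so its cokernels on $M'$ and $M''$ have the same order. Thus
$$|Y|\ge|M'/(\lambda^k-1)M'|\ge|A/(\lambda^k-1)A|.$$
In characteristic $p$, the right side is $p^k$.

In characteristic zero, let $a\prod_{j=1}^h(X-\lambda_j)$ be the primitive integer minimal polynomial of $\lambda$. The right side is the resultant $|a|^k\prod_j|\lambda_j^k-1|$. By Kronecker's theorem, $|a|\prod_j\max(1,|\lambda_j|)>1$.

It remains to handle the roots on the unit circle. None is a root of unity. So there is $c_0>0$ such that each of them satisfies $|\lambda_j^k-1|<c_0$ at most once in any $h+1$ consecutive values of $k$. Hence $|Y|\ge e^{ck}$ for a set of $k$ with bounded gaps, as required. ∎

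## 6. Proof of Theorem C

One direction is Theorem A. For the other, we use three published results.

* **[LS]** In a primitive group of degree $n$, every nonidentity element moves at least $n/3$ points, unless the group lies between $\mathrm{Alt}(m)^r$ and $\mathrm{Sym}(m)\wr\mathrm{Sym}(r)$, acting on $r$-tuples of $k$-subsets of an $m$-set.
* **[BT, Theorem 4.1]** A finite group $G$ with a Cayley graph of diameter at least $|G|^{\epsilon}$ has a subgroup of bounded index with a cyclic quotient of order at least a constant times that diameter. The constants depend only on $\epsilon$.
* **[PS]** A finitely generated, residually finite-solvable group with polynomial index growth is linear. Here *polynomial index growth* means that the order of every finite quotient is at most a fixed power of its exponent.

Let $\Gamma$ be finitely generated, residually finite, restricted and polynomially stable. Since $\Gamma$ is restricted, $m$ is bounded in the exceptional case of [LS]. In that case a nonidentity element moves at least a proportion $1/\binom mk$ of the points. So $\Gamma$ is $\mu$-spread for some $\mu>0$.

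Apply Proposition 4.2 to the regular action of a finite quotient $G$ of $\Gamma$, with $Q=G$ and $D=\operatorname{diam}G$. We get
$$|G|\le\max\{C_0D,\;F_\Gamma(C_0D)+1\}\le CD^C.$$
By [BT], after passing to a normal core, there is $c>0$ such that:

> $(\dagger)$ Every finite quotient $G$ of $\Gamma$ has a normal subgroup $G_0$ of bounded index with a cyclic quotient of order at least $c|G|^c$.

In particular, $\Gamma$ has polynomial index growth.

Next we bound the finite quotients $G$ with trivial solvable radical. (Under a diameter hypothesis on all finite coset spaces, a corresponding result is proved in [Guo].) The socle $T$ of such a group is a product of $k$ nonabelian simple groups, and $G/T\le\mathrm{Out}(T)$. The group $G_0\cap T$ is normal in $T$, hence perfect. So $(\dagger)$ gives an element of $\mathrm{Out}(T)$ of order at least $c|T|^c$.

On the other hand, every element of $\mathrm{Out}(T)$ has order at most $g(k)\prod_i|\mathrm{Out}(T_i)|$. Here $T_i$ runs over the distinct isomorphism types of simple factors, and $g(k)=e^{o(k)}$ is the largest order of an element of $\mathrm{Sym}(k)$. The classification gives $|\mathrm{Out}(T_i)|=|T_i|^{o(1)}$, so this bound is $|T|^{o(1)}$. Therefore $|T|$ is bounded, and so is $|G|$, say by $n_0$.

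Let $\Gamma_1$ be the intersection of the normal subgroups of $\Gamma$ of index at most $n_0$. It has finite index, and its image in every finite quotient of $\Gamma$ lies in the solvable radical. So all finite quotients of $\Gamma_1$ are solvable. It also inherits polynomial index growth, because replacing a normal subgroup of $\Gamma_1$ by its core in $\Gamma$ preserves the exponent of the quotient. By [PS], $\Gamma_1$ is linear.

By Mal'cev's theorem, $\Gamma_1$ is residually a linear group of fixed degree over finite fields. These finite images are solvable, and have bounded derived length by Zassenhaus's theorem. So $\Gamma_1$ is solvable. Theorem B now shows that $\Gamma$ is virtually nilpotent. ∎

## 7. Proof of Theorem D

Proposition 4.2, with $Y=Q=(\mathbb Z/k)^d$, gives $F_{\mathbb Z^d}(x)\gg x^d$. This also recovers the lower bound on $\mathrm{SR}_{\mathbb Z^d}$ from [BM].

For the upper bound, let $\sigma_1,\dots,\sigma_d\in\mathrm{Sym}(X)$ have defect at most $\delta$ for the commutator relations, and put $n=|X|$. Constants now depend only on $d$. Let $Z$ be the set of points at which some two of the $\sigma_i^{\pm1}$ fail to commute, so that $|Z|=O(\delta n)$. We show that, for every integer $R\ge1$, the permutations can be made to commute by changing
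$$O\big(n/R+|Z|R^{d-1}\big)\tag{5}$$
values. Taking $R=\lceil\delta^{-1/d}\rceil$ then proves the theorem.

Write $|v|$ for the $\ell^1$ norm. A *box* is a product of intervals. Let $r(x)\in[0,\infty]$ be the distance from $x$ to $Z$ in the Schreier graph. A word of length at most $r(x)$ can be reordered without changing its value at $x$. So $x+v$ is well defined for $v\in\mathbb Z^d$ with $|v|\le r(x)$.

A *period* at $x$ is a nonzero such $v$ with $x+v=x$. It is then also a period at every $y$ with $\operatorname{dist}(x,y)+|v|\le r(x)$. Put
$$s(x)=\min\{R,\ r(x),\ \text{the length of a shortest period at }x\}.$$
The function $s$ is 1-Lipschitz, and $v\mapsto x+v$ is injective for $|v|<s(x)/2$.

Put $K=100d^2$, and let $L$ be a sufficiently large constant. Call $x$ *near* if $r(x)\le LR$, and *far* otherwise.

**Step 1: the near points.** We claim that
$$\sum_{y\text{ near}}\frac1{1+s(y)}=O(|Z|R^{d-1}).\tag{6}$$

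Fix a power of two $h\le LR$, and consider the points $y$ with $h\le r(y)<2h$. For each, choose $z\in Z$ and $v$ with $|v|=r(y)$ and $y+(-v)=z$. Every geodesic word for $v$ leads from $z$ to $y$.

If $y$ and $y'$ have the same $z$, then $\operatorname{dist}(y,y')\le|v-v'|$. To see this, choose geodesic words for $v$ and $v'$ with a longest possible common initial part. So the points under consideration split into $O(|Z|)$ classes of diameter at most $h/2$.

In each class, choose $y$ minimising $s$. The class lies in $\{y+a:|a|\le h/2\}$. If $s(y)\ge h/(2L)$, it contributes $O(h^{d-1})$ to (6). Otherwise $s(y)=|w|$ for a period $w$ at $y$. Since $y+a=y+(a+w)$, the class then has at most
$$\#\{a:|a|\le h/2<|a+w|\}=O(|w|h^{d-1})$$
points, so it again contributes $O(h^{d-1})$. Summing over $h$, using $d\ge2$, and adding the points of $Z$ proves (6).

**Step 2: charts at far points.** Let $x$ be far, and put $R_i=(Kd)^iR$. Choose the least $i\le d$ for which the periods of length at most $R_i$ and those of length at most $R_{i+1}$ span the same subspace $V\subseteq\mathbb R^d$. Put $R'=dR_i$. Let $\Lambda$ be generated by the periods of length at most $KR'=R_{i+1}$. Every point of $V$ is within $R'$ of $\Lambda$.

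The Steinitz lemma states that vectors of norm at most one in $\mathbb R^d$ with sum zero can be ordered so that all partial sums have norm at most $d$. Hence an element of $\Lambda$ of length at most $KR'$ is a sum of generating periods whose partial sums have length at most $2dKR'$. As $L$ is large, each partial sum in turn fixes $x$. Therefore
$$x+a=x+b\iff a-b\in\Lambda\qquad(|a|,|b|\le KR'/2).\tag{7}$$
Put $\ell=s(x)$. Nonzero vectors of $\Lambda$ have length at least $\ell$. The data $V,\Lambda,R',\ell$ are the same at all points within $LR/4$ of $x$.

Choose $I\subseteq\{1,\dots,d\}$, depending only on $V$, so that the coordinate vectors indexed by $I$ give a basis of $\mathbb R^d/V$ of maximal volume. Let $p:\mathbb R^d\to\mathbb R^I$ be the projection along $V$. By Cramer's rule, $\|p(a)\|_\infty\le|a|$. We use the sup metric on $\mathbb R^I$, which is a single point if $I=\emptyset$.

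A class $a\in\mathbb Z^d/\Lambda$ has a representative of length at most $d\|p(a)\|_\infty+R'$. By (7), the set $\{a\in\mathbb Z^d/\Lambda:\|p(a)\|_\infty\le10dR'\}$ therefore embeds in $X$, compatibly with the $\sigma_i$. This is the *chart* at $x$.

For a box $J\subseteq\mathbb R^I$ in this range, let $[J]\subseteq X$ be the image of $p^{-1}(J)$. If $J$ is half-open with integer side lengths, then
$$|[J]|=\operatorname{vol}(J)\cdot[\mathbb Z^d:\Lambda+\mathbb Z^I].\tag{8}$$

Choose a maximal $R$-separated set $x_1,x_2,\dots$ of far points. Let $W_j$ be the set $[J]$ for $J=[-R',R']^I$ in the chart at $x_j$. Then
$$B(x_j,R)\subseteq W_j\subseteq B(x_j,(d+1)R').$$
So the $W_j$ cover the far points. By a packing argument in $\mathbb Z^d$, each meets $O(1)$ others, and hence $\sum_j|W_j|=O(n)$.

If $W_i$ meets $W_j$, their data coincide, and $W_i$ corresponds to a translated box in the chart at $x_j$. So $W_j\setminus\bigcup_{i<j}W_i$ is a disjoint union of $O(1)$ sets $[J]$, with $J$ a box. We call these sets *cells*.

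**Step 3: a tile in each cell.** Fix a cell $[J]$. The lattice $\Lambda'=\Lambda+\ell\mathbb Z^I$ has finite index in $\mathbb Z^d$ and has no nonzero vector shorter than $\ell$.

Put $t=\lfloor(\ell-1)/(2d)\rfloor$. Choose a maximal $\Lambda'$-invariant set of centres in $\mathbb Z^d$ at mutual sup distances greater than $t$, and order its finitely many $\Lambda'$-orbits. The cubes of radius $t$ about the centres cover $\mathbb Z^d$, and cubes in the same orbit are disjoint. Let $\psi(a)$ be the centre, in the earliest possible orbit, whose cube contains $a$.

The map $\psi$ is $\Lambda'$-equivariant, and $|\psi(a)-a|\le\ell$. A cube of diameter at most $\ell$ meets only $O(1)$ of the cubes above. It therefore splits into $O(1)$ boxes on each of which $\psi$ is constant.

Call the distance from a point of $J$ to $\mathbb R^I\setminus J$ its *depth*. Choose a possibly empty half-open box $J'\subseteq J$, with side lengths divisible by $\ell$, that contains all points of depth at least $5\ell$ and none of depth less than $3\ell$. Define the *tile*
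$$T=\{a\in\mathbb Z^d/\Lambda:p(\psi(a))\in J'\},$$
and view it in $X$ through the chart.

If nonempty, $T$ is a fundamental domain in $\mathbb Z^d/\Lambda$ for the lattice generated by the side vectors of $J'$. So it carries a $\mathbb Z^d$-action that agrees with the $\sigma_i$ on every edge staying in $T$. Moreover:

1. every point within distance $\ell$ of $T$ lies in the cell $[J]$;
2. $T$ contains every point of $[J]$ whose projection has depth at least $6\ell$;
3. in the chart, $T$ meets each cube of diameter at most $\ell$ in a union of $O(1)$ boxes.

By property 1, distinct tiles are disjoint and non-adjacent.

**Step 4: filling the rest with boxes.** Let $U$ be the complement of the union of the tiles. For $x\in X$, put
$$\tau(x)=\lfloor s(x)/(100d)\rfloor,\qquad C(x)=x+\{-\tau(x),\dots,\tau(x)\}^d.$$
Choose a maximal subset of $U$ in which distinct points satisfy $\operatorname{dist}(x,x')>\min(\tau(x),\tau(x'))$, and order it. The cubes about the chosen points cover $U$. Call their union $U^+$.

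Since $s$ is 1-Lipschitz, intersecting cubes have comparable sizes, and each is a cube in the coordinates centred at the other. By the separation of the centres, each chosen cube meets $O(1)$ others.

A cube meeting a tile with parameter $\ell$ has diameter at most $\ell$. By properties 1 and 3, it meets only that tile, and does so in a union of $O(1)$ boxes. So removing the tiles and the earlier cubes from a chosen cube $C(x)$ leaves a disjoint union of $O(1)$ boxes. Taken over all chosen cubes, these boxes partition $U$.

Close each box into a torus, and use the action of Step 3 on each tile. This defines a $\mathbb Z^d$-action on $X$. Every altered edge has an endpoint on a face of one of the boxes, because tiles are non-adjacent. The number of face points coming from $C(x)$ is
$$O\big((1+\tau(x))^{d-1}\big)=O\Big(\sum_{y\in C(x)}\frac1{1+s(y)}\Big).$$
By bounded overlap, the total number of changes is $O\big(\sum_{y\in U^+}(1+s(y))^{-1}\big)$.

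The near points contribute $O(|Z|R^{d-1})$, by (6). A far point $y\in U^+$ lies in a cell, has $s(y)=\ell$ for that cell, and is within $\ell$ of $U$. By property 2, its projection has depth at most $7\ell$. By (8), the cells of $W_j$ contain $O(\ell|W_j|/R)$ such points. So the far points contribute $O(\sum_j|W_j|/R)=O(n/R)$. This proves (5). ∎

## 8. Adding points does not help for BS(1,2)

The proof of Theorem B uses that the corrected action must be on the same set. For $\mathrm{BS}(1,2)=\langle a,t\mid tat^{-1}=a^2\rangle$, the lower bound $\mathrm{SR}(\delta)\gg1/\log(1/\delta)$ persists even if arbitrarily many points may be added.

Let $k\ge3$, $N=2^k-1$ and $X=\mathbb Z/N\times\mathbb Z/2$. Write residues in $[0,N-1]$ with $k$ binary digits. Let $\beta(x)$ be the leading digit of $x$, and let $\omega(x)$ be its digit sum modulo 2. Put
$$a(x,e)=(x+1,e),\qquad t(x,e)=(2x,e+\beta(x)).$$
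The relation $ta=a^2t$ fails for exactly two values of $x$, so the defect is $2/N$.

Doubling rotates the digits, so $t^k(x,e)=(x,e+\omega(x))$. Thus $a$ and $t^kat^{-k}$ fail to commute at $(x,e)$ whenever $\omega(x)\ne\omega(x+2)$. This happens for all $x\le N-3$ with $x\equiv0,1\pmod4$, hence on at least a third of $X$.

The commutator $[a,t^kat^{-k}]$ is trivial in $\mathrm{BS}(1,2)$ and has length $4k+4$. So every action on a superset of $X$ differs from $(a,t)$ in at least $|X|/(12k+12)$ values on $X$.
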